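# THE SPECTRAL RADIUS OF A RANDOM MATRIX WITH HEAVY TAILED ENTRIES

Claude

*Autonomous unpublished manuscript*

We determine the asymptotic size of the spectral radius $\rho_n$ of an $n\times n$ matrix with independent identically distributed entries of infinite variance. The entries satisfy $P(|\xi|>t)\sim t^{-\alpha}$ with $0<\alpha\le2$, and are suitably centered if $\alpha\ge1$. For $\alpha<2$ we show that $\rho_n/(n\log n)^{1/\alpha}$ tends to one in probability, and that $\rho_n$ is asymptotically the largest geometric mean of the moduli of the entries along a cycle. For $\alpha=2$ no single cycle accounts for the spectral radius, and $\rho_n^2/(n\log n)$ tends to $1+1/\sqrt2$. In neither case does the convergence hold almost surely. The proofs rest on path expansions and on extreme value estimates along paths.

## 1. Introduction.

1.1. *Motivation and background.* Let $\{\xi_{ij}:i,j\ge1\}$ be independent copies of a complex random variable $\xi$, and let $X_n=(\xi_{ij})_{i,j\le n}$. We are interested in the *spectral radius*

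$$\rho_n:=\rho(X_n)=\max\{|z|:z\text{ is an eigenvalue of }X_n\},$$

which is the growth rate of the linear evolution $u_{k+1}=X_nu_k$.

If $\xi$ has mean zero and variance one, then $\rho_n/\sqrt n\to1$ in probability. The lower bound comes from the circular law; see the survey [5]. The upper bound was proved under higher moment conditions by Geman [10] and by Bai and Yin [2], and for symmetric entries with $2+\varepsilon$ moments by Bordenave, Caputo, Chafaï and Tikhomirov [4]. Bordenave, Chafaï and García-Zelada [6] removed all extra conditions.

This leaves open the case of infinite variance. For tails of index $\alpha<2$, Bordenave, Caputo and Chafaï [3] showed, under regularity assumptions, that the eigenvalue distribution of $n^{-1/\alpha}X_n$ has a limit with unbounded support. Hence $\rho_n\gg n^{1/\alpha}$. The operator norm, on the other hand, is governed by the largest entry and has the much larger order $n^{2/\alpha}$; see [1]. We know of no earlier result that determines the order of $\rho_n$. The difficulty is that a large entry $\xi_{ij}$ affects the eigenvalues only to the extent that mass can return from $j$ to $i$.

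Our starting point is the approach of van der Hofstad, Mörters and Sidorova [12] to the parabolic Anderson model with heavy tailed potential. As the total mass has no moments, they expand it in paths and compare it with a random variational problem, in which the height of an extreme value is set against the cost of reaching it. Their sharpest bound comes from limiting the extreme values that a single path can see. A related reduction for last passage percolation appears in [11]. The corresponding variational problem for the spectral radius is

$$\Lambda_n:=\max_{k\ge1}\ \max_{i_1,\dots,i_k\le n\text{ distinct}}|\xi_{i_1i_2}\xi_{i_2i_3}\cdots\xi_{i_ki_1}|^{1/k}.$$

We find two regimes:

- For $\alpha<2$, the variational problem is sharp. Both $\rho_n$ and $\Lambda_n$ are equivalent to $(n\log n)^{1/\alpha}$. In contrast to the operator norm, the leading term is *deterministic*.
- For $\alpha=2$, the variational problem gives the correct order, but $\rho_n$ exceeds it by the factor $(1+1/\sqrt2)^{1/2}$.

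The scale $(n\log n)^{1/\alpha}$ is known from products of *independent* matrices with stable entries, which are exactly solvable; see [7, 8]. Those computations do not apply to the powers of one matrix.

1.2. *Main results.* We assume that, for some $0<\alpha\le2$,

$$\lim_{t\to\infty}t^\alpha P(|\xi|>t)=1\tag{1.1}$$

and

$$\sup_{t>0}\,t^{\alpha-1}\big|E[\xi;|\xi|\le t]\big|<\infty.\tag{1.2}$$

Any other positive limit in (1.1) can be reduced to one by scaling. Given (1.1), the centering condition (1.2) is automatic for $\alpha<1$ and equivalent to $E\xi=0$ for $\alpha>1$. For $\alpha=1$ it holds, for example, if $\xi$ is symmetric. No density is required.

THEOREM 1.1 (Weak asymptotics for $\alpha<2$). *Suppose that* (1.1) *and* (1.2) *hold with $0<\alpha<2$. Then*

$$\frac{\rho_n}{(n\log n)^{1/\alpha}}\to1\qquad\text{in probability.}$$

THEOREM 1.2 (Weak asymptotics for $\alpha=2$). *Suppose that* (1.1) *holds with $\alpha=2$ and that $E\xi=0$. Then*

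$$\frac{\rho_n^2}{n\log n}\to1+\frac1{\sqrt2}\qquad\text{in probability.}$$

REMARK 1. For $\alpha=2$ the entries truncated at $\sqrt n$ have variance $(1+o(1))\log n$. The finite variance theory would therefore suggest the limit one in Theorem 1.2.

The next theorem solves the variational problem. It shows that $\rho_n/\Lambda_n\to1$ precisely when $\alpha<2$.

THEOREM 1.3 (The optimal cycle). *Under* (1.1) *alone, $\Lambda_n/(n\log n)^{1/\alpha}\to1$ in probability.*

Finally, the weak and the almost sure behavior differ.

THEOREM 1.4 (Almost sure upper limit). *Under* (1.1) *and* (1.2), *almost surely,*

$$\limsup_{n\to\infty}\frac{\rho_n}{(n\log n)^{1/\alpha}}=\infty.$$

REMARK 2. Theorem 1.1 does not extend to all regularly varying tails by replacing $n^{1/\alpha}$ with the usual quantile $a_n$. Take $\alpha<1$ and $\xi\ge1$ with $P(\xi^\alpha>t)=t^{-1}e^{-\sqrt{\log t}}$. Then $a_n^\alpha=ne^{-(1+o(1))\sqrt{\log n}}$, while the cycle of length two through the largest entry gives $\rho_n^\alpha\ge ne^{-(1+o(1))\sqrt{(\log n)/2}}$. So $\rho_n/a_n$ exceeds every power of $\log n$. We do not treat such tails, nor the fluctuations of $\rho_n$.

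1.3. *Outline of the proofs.* We first explain the scale heuristically. Give the edge $e=(i,j)$ the weight $w_e=|\xi_e|^\alpha/(n\lambda)$. For the edges leaving one vertex, the numbers $\log w_e$ resemble a Poisson process with intensity $\lambda^{-1}e^{-x}\,dx$ on $(-\log n,\infty)$. A rise of size $h$ in the partial sums along a path thus costs a factor $e^{-h}$. As there are only $n$ starting points, rises much beyond $\log n$ do not occur.

Around a cycle of weight about one, the partial sums are then confined to a window of length $\log n$. Each step contributes $(\log n)/\lambda$ to the expected number of such cycles, so the threshold is $\lambda=\log n$. For $\alpha<2$, cycles of much smaller weight do not matter. For $\alpha=2$ their number compensates for their weight, and the window may slide downward. This produces the constant $1+1/\sqrt2$.

In Section 2 we turn this picture into a fractional moment estimate for sums over paths and cycles. We use three known devices: restrictions on subpaths, as for minimum mean cycles [15]; fractional moments combined with a decomposition into skeletons [9]; and comparison of polynomials one variable at a time [14].

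Section 3 contains the upper bounds. Following [6], we show that $\det(1-zA)$ has no zeros in the unit disc, where $A$ is the normalized matrix.

Section 4 contains the lower bounds. Here a good cycle is not enough, because of cancellations. We show instead that deleting a small block of rows hardly changes the evolution of a point mass. This makes the block independent of the current state, and lets us follow the mass for $K\log n$ steps with $K$ arbitrarily large. Resampling one row then turns large mass into a large trace. Theorems 1.3 and 1.4 are deduced in Section 5.

## 2. Notation and preliminary results.

We write $L=\log n$, $[n]=\{1,\dots,n\}$ and $\theta=1/\sqrt2$, and put

$$\kappa=1\quad\text{if }\alpha<2,\qquad\kappa=1+\theta\quad\text{if }\alpha=2.$$

Note that $(1+\theta)\theta=\theta+\frac12$. An event holds *with high probability* if its probability tends to one. Constants $C$ may depend on the law of $\xi$ and on fixed parameters, and $n$ is always assumed large.

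By (1.1) and (1.2), for every fixed $j>\alpha$ and all $b\in\mathbb C$,

$$P(|b\xi|>1)+\big|E[b\xi;|b\xi|\le1]\big|+E[|b\xi|^j;|b\xi|\le1]\le C|b|^\alpha.\tag{2.1}$$

A random variable $W\ge0$ is called *standard* if $tP(W>t)\to1$. An example is $|\xi|^\alpha$. For standard $W$, integration by parts gives

$$E[W;a<W\le b]=\int_a^bP(W>t)\,dt+O(1),\qquad\text{uniformly in }0\le a<b.\tag{2.2}$$

2.1. *Expansions in paths and cycles.* We work on the complete directed graph on $[n]$, with loops. Paths and cycles do not repeat vertices, and a path may consist of one vertex. For a set $F$ of edges, $|F|$ is its cardinality. For any array $(A_e)$ we write $A(F)=\prod_{e\in F}A_e$.

Let $\mathcal C$ be the family of nonempty unions of vertex-disjoint cycles. Let $\mathcal D$ be the family of vertex-disjoint unions of one path ending at $n$ and any number of cycles. The first vertex of this path is the *source*. For a matrix $A$ and a subfamily $\mathcal A$ of $\mathcal C$ or $\mathcal D$, put

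$$P_{\mathcal A}(z)=\sum_{F\in\mathcal A}(-1)^{\#\{\text{cycles of }F\}}A(F)z^{|F|}.$$

The Leibniz formula and Cramer's rule give

$$\det(1-zA)=1+P_{\mathcal C}(z),\qquad\det(1-zA)\,[(1-zA)^{-1}]_{in}=P_{\mathcal D(i)}(z),\tag{2.3}$$

where $\mathcal D(i)$ consists of the elements of $\mathcal D$ with source $i$.

2.2. *Comparison of fractional moments.* The following lemma replaces the entries by positive weights, at an arbitrarily small cost per edge.

LEMMA 2.1 (Comparison). *Let $\eta>0$, let $\sigma<1$ be sufficiently close to one, and put $s=\alpha\sigma$. There is a standard $W$ such that, for independent copies $W_e$, any $0<r\le2$ and any coefficients $c_F$ indexed by sets of edges,*

$$E\Big|\sum_Fc_F\,\xi(F)\Big|^s\le E\Big(\sum_F|c_F|^r\big((1+\eta)^{|F|}W(F)\big)^{r/\alpha}\Big)^{s/r}.$$

PROOF. Let $P(V>t)=1/t$ for $t\ge1$, and let $U$ be independent and uniform on the unit circle. Put $W=V\vee T$, with $T$ to be chosen, and $\xi'=((1+\eta)W)^{1/\alpha}U$. We claim that

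$$E|1+b\xi|^s\le E|1+b\xi'|^s\qquad\text{for all }b\in\mathbb C.\tag{2.4}$$

By concavity, $|1+z|^s\le1+s\operatorname{Re}z+\frac s2|z|^2$. For $|z|>1$ we use instead $|1+z|^s\le|z|^s+4|z|^{\alpha/2}$. Hence, by (1.1), (2.1) and (2.2), as $b\to0$,

$$E|1+b\xi|^s-1\le\begin{cases}\big(\frac1{1-\sigma}+C+o(1)\big)|b|^\alpha,&\alpha<2,\\[2pt](\sigma+o(1))|b|^2\log|b|^{-2},&\alpha=2,\end{cases}$$

where $C$ does not depend on $\sigma$.

The function $\varphi(x)=E|1+xU|^s$ is nondecreasing by subharmonicity. Since $\varphi(x)=x^s\varphi(1/x)$, we have $\varphi(x)\ge1\vee x^s$. Parseval's identity for $(1+z)^{s/2}$ also gives $\varphi(x)\ge1+s^2x^2/4$ for $x\le1$. Using $W\ge V$ we obtain, for $x=(1+\eta)|b|^\alpha\le1$,

$$E|1+b\xi'|^s-1\ge\begin{cases}\frac{\sigma}{1-\sigma}\,x,&\alpha<2,\\[2pt]\sigma^2x\log(1/x),&\alpha=2.\end{cases}$$

For $\sigma$ close to one this proves (2.4) for $|b|\le b_0$, with $b_0>0$ independent of $T$. For $|b|>b_0$, the left side of (2.4) is at most $|b|^sE(b_0^{-1}+|\xi|)^s$ and the right side is at least $|b|^sT^\sigma$. A large $T$ completes the proof of (2.4).

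By scaling and continuity, $E|a+b\xi|^s\le E|a+b\xi'|^s$ for all $a,b$. Our polynomial is affine in each entry, so replacing the entries one by one with copies of $\xi'$ increases its $s$th absolute moment. Given the moduli, the monomials $\xi'(F)$ are orthogonal. Jensen's inequality now gives the statement for $r=2$, and the general case follows from $\|\cdot\|_{\ell^2}\le\|\cdot\|_{\ell^r}$. $\square$

2.3. *Extreme weights along paths.* Let $W_e$ be independent copies of any standard $W$. Fix $\eta,\sigma\in(0,1)$. Let $p>1$ if $\alpha<2$, and $p=1$ if $\alpha=2$. Define

$$\lambda=(1+\eta)\kappa L,\qquad w_e=\frac{W_e}{n\lambda},\qquad\gamma=\frac\sigma p,\qquad Z(\mathcal A)=\sum_{F\in\mathcal A}w(F)^p.$$

PROPOSITION 2.2 (Fractional moments of path sums). *In the case $\alpha<2$, let $p$ be sufficiently close to one, depending on $\eta$ and $\sigma$. Then*

$$EZ(\mathcal C)^\gamma=\begin{cases}o(1),&\alpha<2,\\O(1),&\alpha=2,\end{cases}\qquad\text{and}\qquad EZ(\mathcal D)^\gamma\le Cn^{2(p-1)}.$$

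By monotonicity we may assume $W\ge1$ for the proof. Let $H=(1+\eta/2)L$. A path is *tame* if all its subpaths, including itself, have weight $w\le e^H$. It is *steep* if it is not tame but all its proper subpaths are. A cycle is *wild* if it contains a steep path. Any other cycle $c$ is *light* if $w(c)\le1$, and *heavy* if $w(c)>1$.

LEMMA 2.3 (Expected weights). *Uniformly in the vertices $u,v$, with $\pi$ running over the paths from $u$ to $v$:*

(a) $t(u,v):=E\sum_{\pi\text{ tame}}w(\pi)^p\le\mathbf 1\{u=v\}+Cn^{2(p-1)-1}$;

(b) $E\sum_{\pi\text{ steep}}w(\pi)^\sigma\le Cn^{-1}e^{-(1-\sigma)H}$;

(c) $E\sum_{c\text{ heavy}}w(c)^\sigma=O(1/L)$;

(d) $\ell_n:=E\sum_{c\text{ light}}w(c)^p$ *is $O(1/L)$ if $\alpha<2$, and $O(1)$ if $\alpha=2$.*

PROOF. Define $\mu(B)=E[W;\log(W/(n\lambda))\in B]$. By (2.2), intervals of length one have bounded $\mu$-measure. Moreover, uniformly over intervals $B$ of length at most $H$ and over $0\le y\le H$,

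$$\mu(B)\le|B|+o(L),\qquad\mu((-\infty,-y])\le H-y+o(L).\tag{2.5}$$

For $k$ distinct edges write $x_i=\log w_{e_i}$, $S_i=x_1+\dots+x_i$ and $\underline S_i=\min_{0\le j\le i}S_j$. For every $g\ge0$,

$$n^kEg(x_1,\dots,x_k)=\lambda^{-k}\int g\,e^{-S_k}\,d\mu^{\otimes k}.\tag{2.6}$$

There are at most $n^{k-1}$ paths with $k\ge1$ edges and given endpoints, and at most $n^k$ cycles with $k$ edges and a marked starting point.

On a steep path, $S_k>H$ and $S_i\in(0,H]$ for $0<i<k$. We integrate first over $x_k$ and then over the other variables in reverse order. This bounds the expectation in (b) by

$$n^{-1}\sum_{k\ge1}\lambda^{-k}(H+o(L))^{k-1}\,Ce^{-(1-\sigma)H},$$

and (b) follows. A heavy cycle can be started at a point from which all partial sums are nonnegative. Then $S_i\in[0,H]$ for $i<k$ and $S_k>0$, and the same computation gives (c).

For the remaining parts, let $J_0=1$ and

$$J_k=\lambda^{-k}\int\mathbf 1\{S_i-\underline S_i\le H\text{ for all }i\le k\}\,e^{(p-1)\underline S_k}\,d\mu^{\otimes k}.$$

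We claim that $J_k\le C((\kappa H+o(L))/\lambda)^k$, so that $\sum_kJ_k\le C$.

If $\alpha<2$, a step with $S_{i+1}\in(\underline S_i,\underline S_i+H]$ contributes at most $H+o(L)$ to the integral. A step with $S_{i+1}\le\underline S_i$ contributes at most $C\sum_{j\ge0}e^{-(p-1)j}=O(1)$. This proves the claim.

If $\alpha=2$, the height $y=S_i-\underline S_i$ moves to $(y+x_{i+1})_+$. Let $\chi(y)=\theta+1-y/H$ on $[0,H]$, so that $\chi(y)=\theta+\int_0^1\mathbf 1\{y\le aH\}\,da$. By (2.5),

$$\int_{x\le H-y}\chi((y+x)_+)\,\mu(dx)\le(1+\theta)(H-y)+(\theta+\tfrac12)H+o(L)=(\kappa H+o(L))\chi(y).$$

As $\theta\le\chi\le\kappa$, iteration proves the claim.

On a tame path $S_k\le\underline S_k+2L$, so (a) follows from (2.6). A light cycle can be started at a point for which $S_k=\underline S_k$. Light cycles of length $k$ therefore contribute at most $J_k$ to $\ell_n$. If $\alpha<2$, the last step is of the second kind above, which improves this bound to $CJ_{k-1}/\lambda$. This proves (d). $\square$

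PROOF OF PROPOSITION 2.2. Follow a path until its initial part first fails to be tame. The shortest final piece of that part with weight above $e^H$ is steep, and what precedes it is tame. Repeating this, we write the path as $T_0B_1T_1\cdots B_mT_m$, with $m\ge0$, steep paths $B_j$, and tame paths $T_j$ that may be trivial. In a wild cycle we choose a steep path $B_1$ and decompose the rest, obtaining $B_1T_1\cdots B_mT_m$.

The *skeleton* of $F$ consists of its heavy cycles, the list $(B_1,\dots,B_m)$ of each wild cycle and, for $F\in\mathcal D$, the list of its path.

Fix a deterministic candidate $\mathfrak s$ for the skeleton. Let $V_{\mathfrak s}$ be the event that its pieces are heavy or steep as prescribed. Consider all ways of completing $\mathfrak s$ to an element of $\mathcal C$, respectively $\mathcal D$, by filling the gaps with tame paths and adding light cycles. Let $Y_{\mathfrak s}$ be the sum, over these completions, of the $p$th power of the weight of the added edges. Then $Y_{\mathfrak s}$ is independent of the weights on $\mathfrak s$, and $Z\le\sum_{\mathfrak s}\mathbf 1_{V_{\mathfrak s}}w(\mathfrak s)^pY_{\mathfrak s}$. Subadditivity and concavity of $x^\gamma$ give

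$$EZ^\gamma\le\sum_{\mathfrak s}E[w(\mathfrak s)^\sigma;V_{\mathfrak s}]\,(EY_{\mathfrak s})^\gamma.\tag{2.7}$$

The pieces in each term have disjoint edges, so expectations factorize. Thus $EY_{\mathfrak s}$ is at most the product of $e^{\ell_n}$, a factor $t(u,v)$ for each gap with endpoints $u,v$, and, in the case of $\mathcal D$, a factor $Cn^{2(p-1)}$ for $T_0$.

Let $\mathsf B$ be the matrix of the expectations in Lemma 2.3(b), and let $\mathsf T=(t(u,v)^\gamma)$. Every entry of $\mathsf{BT}$ is at most $\beta_n/n$, where

$$\beta_n=Cn^{1-\gamma+2(p-1)-(1-\sigma)(1+\eta/2)}.$$

At $p=1$ the exponent equals $-(1-\sigma)\eta/2$, so $\beta_n\to0$ for $p$ close to one. The lists of length $m\ge1$ contribute at most $\operatorname{tr}(\mathsf{BT})^m$ for a wild cycle, and at most a column sum of $(\mathsf{BT})^m$ for the path. Both are bounded by $\beta_n^m$.

By Lemma 2.3(c), the sum over all choices of one heavy cycle or one wild list is therefore $o(1)$. The sum over nonempty sets of these is at most $e^{o(1)}-1$. For the empty skeleton in $\mathcal C$ we have $EY_{\mathfrak s}\le e^{\ell_n}-1$. Hence (2.7) yields

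$$EZ(\mathcal C)^\gamma\le(e^{\ell_n}-1)^\gamma+o(1)e^{\gamma\ell_n},\qquad EZ(\mathcal D)^\gamma\le Cn^{2(p-1)}e^{\gamma\ell_n},$$

and Lemma 2.3(d) completes the proof. $\square$

## 3. The upper bound.

In this section and the next, fix $\eta\in(0,1/4)$ and put $\delta=\eta/20$. Choose $\sigma\ge1-\delta/2$ as in Lemma 2.1. Then choose $p\le\min\{1+\delta/2,2/\alpha\}$ as in Proposition 2.2, so that $\gamma\ge1-\delta$. Let $s=\alpha\sigma$ and

$$D=(1+\eta)^3\kappa nL,\qquad A=D^{-1/\alpha}X_n,\qquad q(z)=\det(1-zA),\qquad R=(1+\eta)^{1/(2\alpha)}.$$

PROPOSITION 3.1 (No zeros in the unit disc). *With high probability, $\min_{|z|\le1}|q(z)|\ge1/L$.*

This implies $\rho_n^\alpha<D$ with high probability. As $\eta$ is arbitrary, the upper bounds in Theorems 1.1 and 1.2 follow.

3.1. *Bounds on the expansions.* We say that $\mathcal A\subset\mathcal C$ has *density at most $d$* if, for every $F\in\mathcal C$, a uniform random permutation of $[n]$ maps $F$ into $\mathcal A$ with probability at most $(|F|+1)d$. For $\mathcal A\subset\mathcal D$ the definition is the same, with permutations that fix $n$.

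LEMMA 3.2 (Subfamilies of small density). *If $\mathcal A\subset\mathcal C$ has density at most $d$, then*

$$E\max_{|z|\le R}|P_{\mathcal A}(z)|^s\le Cd^\gamma EZ(\mathcal C)^\gamma,$$

*where $Z$ is formed with the weights from Lemma* 2.1. *The same holds with $\mathcal D$ in place of $\mathcal C$. In both cases the bound is at most $Cn^{3\delta}d$ if $d\ge n^{-2}$.*

PROOF. Let $P_k$ be the coefficient of $z^k$, and let $\mathcal A_k$ consist of the elements of $\mathcal A$ with $k$ edges. Lemma 2.1 with $r=\alpha p$ gives

$$E|P_k|^s\le(1+\eta)^{-k\sigma}EZ(\mathcal A_k)^\gamma.$$

The law of the weights is invariant under relabeling the vertices. Jensen's inequality over a random relabeling shows that $EZ(\mathcal A_k)^\gamma\le((k+1)d)^\gamma EZ(\mathcal C)^\gamma$, and likewise for $\mathcal D$. Finally,

$$\max_{|z|\le R}|P_{\mathcal A}(z)|^s\le C\max_kR^{3ks/2}|P_k|^s\le C\sum_k(1+\eta)^{3k\sigma/4}|P_k|^s.$$

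Taking expectations proves the bound. The last statement follows from Proposition 2.2 and $d^\gamma\le n^{2\delta}d$. $\square$

For $\alpha<2$ we take $\mathcal A=\mathcal C$ and find that $\max_{|z|\le1}|q(z)-1|\to0$ in probability. This proves Proposition 3.1 in that case.

3.2. *The case $\alpha=2$.* Here Lemma 3.2 shows only that $\max_{|z|\le R}|q|$ is tight. As in [6], we exclude zeros by studying traces of fixed powers.

LEMMA 3.3 (No dominant vertex). *For every fixed $k$,*

$$\max_{v}\sum_{c\ni v,\,|c|=k}|A(c)|^2\to0\qquad\text{in probability.}$$

PROOF. With high probability all $|\xi_e|^2$ agree with $W_e:=|\xi_e|^2\wedge n^3$, and $EW_e\le4L$. For deterministic $y_e\ge0$ with sum $Y$,

$$P\Big(\sum_eW_ey_e>t\Big)\le CY/t\qquad\text{if }t\ge8LY.\tag{3.1}$$

Indeed, some summand exceeds $t$ with probability at most $CY/t$. After truncating the summands at $t$, the sum has mean at most $t/2$ and variance at most $CtY$.

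Fix $v$. It suffices to show, for each $a>0$, that the total $W$-weight of the $k$-cycles through $v$ exceeds $a(nL)^k$ with probability $O(1/(nL))$. This is clear for $k=1$.

For $k\ge2$, color the other vertices independently and uniformly with $1,\dots,k-1$. Call a path or cycle from $v$ *proper* if its $j$th vertex after $v$ has color $j$, for each $j<k$ that occurs. A given cycle is proper with a probability $a_k>0$. So, given the weights, the proper cycles carry at least a fraction $a_k/2$ of the total weight with probability at least $a_k/2$. We may therefore fix the coloring and count only proper cycles.

Let $Y_j$ be the total weight of the proper paths with $j<k$ edges, and $Y_k$ that of the proper cycles. Then $Y_0=1$ and $EY_j\le(4nL)^j$. Given the earlier edges, $Y_{j+1}$ is a sum as in (3.1), with $Y\le nY_j$ if $j<k-1$, and $Y=Y_{k-1}$ in the last step. Put $t_j=an(8nL)^j$ for $j<k$, and $t_k=a(8nL)^k$. By (3.1),

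$$P(Y_j\le t_j,\ Y_{j+1}>t_{j+1})=O(1/(nL)),\qquad0\le j<k.$$

As $Y_0\le t_0$, we get $P(Y_k>t_k)=O(1/(nL))$ for every $a>0$. $\square$

LEMMA 3.4 (Traces of fixed powers). *For every $\varepsilon>0$ there is $K$ such that, for every fixed $\ell$,*

$$\limsup_{n\to\infty}P\Big(\sum_{k=1}^\ell\frac{R^k}k|\operatorname{tr}A^k|>K\Big)\le\varepsilon.$$

PROOF. We first treat the matrix $\tilde A$ obtained by multiplying the entries by independent symmetric signs. Let $Z=Z(\mathcal C)$ be formed with $W_e=|\xi_e|^2$. It is tight by Proposition 2.2, and $\sum_{|c|=k}|A(c)|^2\le(1+\eta)^{-2k}Z$.

Averaging $|\operatorname{tr}\tilde A^k|^2$ over the signs leaves the pairs of closed walks that together use each edge an even number of times, as in [4]. Halving the multiplicities gives a multigraph with equal in- and out-degrees. It splits into cycles $c_1,\dots,c_m$ of total length $k$, and the pair has absolute weight $\prod_j|A(c_j)|^2$.

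If these cycles are vertex-disjoint, then either both walks traverse the same $k$-cycle, or each traverses its own cycle of length $k/2$ twice. All other pairs contribute at most

$$C_k(1+Z)^{k+1}\max_v\sum_{c\ni v,\,|c|\le k}|A(c)|^2,$$

which tends to zero in probability by Lemma 3.3. Up to such an error,

$$E\big[|\operatorname{tr}\tilde A^k|^2\,\big|\,A\big]\le k^2(1+\eta)^{-2k}(Z+Z^2).$$

Since $R<1+\eta$, Markov's inequality gives the statement for $\tilde A$.

Let $q_k$ and $\tilde q_k$ be the coefficients of $\det(1-zA)$ and $\det(1-z\tilde A)$. They are tight by Lemma 3.2, and the first $\ell$ traces are fixed polynomials in the first $\ell$ coefficients. So it remains to show that the characteristic functions of $(q_k)_{k\le\ell}$ and $(\tilde q_k)_{k\le\ell}$ differ by $o(1)$.

We attach the signs one at a time. A fixed linear combination of the first $\ell$ coefficients has the form $a_e+b_e\xi_e$, with $a_e,b_e$ independent of $\xi_e$. By (2.1) with $j=3$,

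$$|E\sin\operatorname{Re}(b\xi)|\le C(1\wedge|b|^2).$$

The total change of the characteristic function is thus at most $C\sum_eE(1\wedge|b_e|^2)$.

To bound this sum, replace every entry, on the event that its modulus exceeds $n^3$, by its conditional mean on that event. This changes the sum by $O(n^{-2})$. The new entries are centered and have variance $O(L)$. Since $q_k$ has at most $n^k$ monomials, each with coefficient $\pm D^{-k/2}$, orthogonality bounds the new sum by

$$C\sum_{k\le\ell}kn^kD^{-k}L^{k-1}=O(1/L).\qquad\square$$

PROOF OF PROPOSITION 3.1 FOR $\alpha=2$. Let $g_\ell(z)=\sum_{k\le\ell}z^k\operatorname{tr}A^k/k$. Given $\varepsilon>0$, there is $K$ independent of $\ell$ such that $|q|\le K$ and $|g_\ell|\le K$ on $\{|z|\le R\}$, with probability at least $1-\varepsilon$ for large $n$. The function $q-e^{-g_\ell}$ vanishes to order at least $\ell+1$ at zero. By Schwarz's lemma it is bounded by $(K+e^K)R^{-\ell}$ on the unit disc. For large $\ell$ this gives $|q|\ge e^{-K}/2$ there. $\square$

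## 4. The lower bound.

For $I\subset[n-1]$, let $A_I$ be the matrix $A$ with the rows in $I\cup\{n\}$ set to zero. With $e_n$ the last coordinate vector, define

$$u^I_k=(A_I)^ke_n,\qquad u_k=u_k^\varnothing,\qquad q_I(z)=\det(1-zA_I).$$

The *mass* of a vector $v$ is $m(v)=\sum_i|v(i)|^\alpha$, and $\|\cdot\|$ denotes the supremum norm on the closed unit disc. As $A-A_\varnothing$ has rank at most one,

$$q=q_\varnothing\,(1-f),\qquad\text{where}\quad f(z)=\sum_{k\ge1}f_kz^k,\quad f_{k+1}=\sum_jA_{nj}u_k(j).\tag{4.1}$$

4.1. *Removing a block of rows.*

LEMMA 4.1 (Perturbation bounds). *There is an event $\mathcal E$ of high probability on which $q_\varnothing$ has no zeros in the closed unit disc and*

$$\|f\|^\alpha\le n^{\eta-1},\qquad m(u_k)\le n^\eta\quad\text{for all }k.\tag{4.2}$$

*Moreover, let $I\subset[n-1]$ be nonempty with $\beta:=|I|/n\le n^{-\eta}$. On $\mathcal E$, outside an event of probability $O(n^{-\delta})$ uniformly in $I$, we have for all $k$*

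$$m(u_k-u_k^I)\le n^\eta\beta,\qquad m\big((u_{k+1}-Au_k^I)|_I\big)\le n^\eta\beta^2.\tag{4.3}$$

PROOF. Let $N_i=P_{\mathcal D(i)}$, and let $N_i^I$ be the part of this sum coming from those $F$ that avoid $I$. For $i\in I$, let $\hat N_i^I$ be the part coming from those $F$ that meet $I$ only in $i$. Then $\hat N^I_i=z\sum_jA_{ij}N_j^I$. By (2.3),

$$\sum_kz^ku_k(i)=\frac{N_i}{q_\varnothing},\qquad\sum_kz^ku_k^I(i)=\frac{N_i^I}{q_I},\qquad\sum_kz^{k+1}(Au_k^I)(i)=\frac{\hat N_i^I}{q_I},\tag{4.4}$$

where the last identity is for $i\in I$.

Prescribing a source other than $n$ gives a family of density $O(1/n)$. Requiring a visit to $I$ gives density $O(\beta)$. Prescribing such a source and requiring another vertex to lie in $I$ gives density $O(\beta/n)$. Finally, the elements of $\mathcal C$ through $n$ have density at most $1/n$. By Lemma 3.2 and Markov's inequality, each of the following fails with probability $O(n^{-\delta})$:

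$$\|q-q_\varnothing\|^s\le n^{4\delta-1},\qquad\sum_i\|N_i\|^s\le n^{4\delta},\tag{4.5}$$

$$\|q_\varnothing-q_I\|^s+\sum_{i\in I}\|N_i\|^s+\sum_i\|N_i-N_i^I\|^s\le n^{4\delta}\beta,\qquad\sum_{i\in I}\|N_i-\hat N_i^I\|^s\le n^{4\delta}\beta^2.\tag{4.6}$$

Let $\mathcal E$ be the event that (4.5) and the conclusion of Proposition 3.1 hold. On $\mathcal E$ we have $|q_\varnothing|\ge1/(2L)$ on the unit disc, and under (4.6) the same is true of $q_I$. We apply

$$\frac{N_i}{q_\varnothing}-\frac{N'}{q_I}=\frac{N_i-N'}{q_I}+\frac{N_i(q_I-q_\varnothing)}{q_\varnothing q_I}$$

with $N'=N_i^I$ and with $N'=\hat N_i^I$. By (4.4) and Cauchy's estimate, the vectors $u_k$, $u_k-u_k^I$ and $(u_{k+1}-Au_k^I)|_I$ satisfy $\sum_i|v(i)|^s\le n^{9\delta}\beta^j$, with $j=0,1,2$, respectively. Also $\|f\|^s\le n^{9\delta-1}$. The statements follow, since $m(v)\le(\sum_i|v(i)|^s)^{1/\sigma}$ and $\frac12\le\sigma<1$. $\square$

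4.2. *The gain from one row.* For $\alpha=2$ the growth of the mass depends on how widely it is spread. We therefore use the weighted mass

$$\Phi(v)=\sum_i\psi(|v(i)|^\alpha),\qquad\psi(t)=\begin{cases}t,&\alpha<2,\\t(\theta+g(t)),&\alpha=2,\end{cases}\qquad g(t)=\int_0^1\mathbf 1\{t\le n^{-x}\}\,dx.$$

The function $\psi$ has Lipschitz constant at most two, and $t/2\le\psi(t)\le2t$. For every $a>0$ we have $\big||z+z'|^\alpha-|z|^\alpha\big|\le a|z|^\alpha+C_a|z'|^\alpha$. Consequently,

$$m(v-v')=o(m(v))\quad\text{implies}\quad\Phi(v')=(1+o(1))\Phi(v).\tag{4.7}$$

LEMMA 4.2 (One row). *There is an absolute constant $C_0$ such that the following holds for large $n$, uniformly in $\varepsilon\in[\eta,1/16]$. If $v$ is deterministic with $n^{-\varepsilon}\le m(v)\le n^\varepsilon$, then $y=\sum_jA_{1j}v(j)$ satisfies*

$$nE\big[\psi(|y|^\alpha);|y|^\alpha\le n^{-5\varepsilon}\big]\ge(1-C_0\varepsilon)\Phi(v).$$

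PROOF. Write $m=m(v)$, $b_j=|v(j)|^\alpha$ and $\zeta_j=A_{1j}v(j)$, and ignore the indices with $b_j=0$.

*The case $\alpha<2$.* Let $\tau^\alpha=\sqrt L\,m/D$. We apply (2.1) to the variables $\zeta_i/\tau$, and Chebyshev's inequality to their truncated sum. This shows that, uniformly in $j$, with probability $1-O(L^{-1/2})$,

$$\max_{i\ne j}|\zeta_i|\le\tau\qquad\text{and}\qquad\Big|\sum_{i\ne j}\zeta_i\Big|\le\tau.$$

Intersect this event with the independent event $\{Lm/D<|\zeta_j|^\alpha\le n^{-5\varepsilon}/L\}$. The resulting events are disjoint for different $j$. On the $j$th one, $|y|=(1+o(1))|\zeta_j|$ and $|y|^\alpha\le n^{-5\varepsilon}$. So the quantity to be bounded is at least

$$(1-o(1))\frac nD\sum_jb_j\,E\Big[|\xi|^\alpha;\ \frac{Lm}{b_j}<|\xi|^\alpha\le\frac{Dn^{-5\varepsilon}}{Lb_j}\Big].$$

The lower cutoffs are at least $L$. By (2.2), each expectation is therefore at least $(1-6\varepsilon-o(1))L$. As $nL/D\ge1-3\varepsilon$, the claim follows.

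*The case $\alpha=2$.* Let $h=\sum_jb_jg(b_j)$, so that $\Phi(v)=\theta m+h$ and $0\le h\le m$. Fix $x\in[5\varepsilon,1-4\varepsilon]$ and put $T_j=n^{1-x-2\varepsilon+g(b_j)}$. Since $n^{-g(b)}=1\wedge(b\vee n^{-1})$,

$$\sum_jT_j^{-1}\le2n^{-\varepsilon}\qquad\text{and}\qquad b_jT_j/D\le n^{-x-\varepsilon}.$$

In particular, the event $\{|\xi_{1j}|^2\le T_j\text{ for all }j\}$ has probability $1-o(1)$. Let $E'$ be the expectation conditioned on it. Under $E'$ the $\zeta_j$ are independent, $|\zeta_j|^2\le n^{-x-\varepsilon}$, and (2.2) gives

$$V:=\sum_jE'|\zeta_j|^2=(1+o(1))\frac LD\big((1-x-2\varepsilon)m+h\big).$$

Note that $V\le3m/n=o(n^{-x})$. By (1.2) and the Cauchy–Schwarz inequality,

$$\sum_j|E'\zeta_j|\le C\sum_j\Big(\frac{b_j}{DT_j}\Big)^{1/2}=o(\sqrt V).$$

Hence $E'|y|^2=(1+o(1))V$, while $E'|y|^4\le C(V^2+n^{-x-\varepsilon}V)=o(n^{-x}V)$. It follows that

$$M(x):=nE[|y|^2;|y|^2\le n^{-x}]\ge(1-o(1))nV\ge\kappa^{-1}\big((1-x)m+h\big)-O(\varepsilon)m,$$

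with an absolute constant in the last term. By the definition of $\psi$, the quantity to be bounded is at least

$$\theta M(5\varepsilon)+\int_{5\varepsilon}^{1-4\varepsilon}M(x)\,dx\ge\kappa^{-1}\big((\theta+\tfrac12)m+(1+\theta)h\big)-O(\varepsilon)m=\Phi(v)-O(\varepsilon)m.$$

As $m\le2\Phi(v)$, the proof is complete. $\square$

4.3. *Growth of the mass.* Smaller blocks give better bounds in Lemma 4.1, but they contain fewer extreme values. We balance these two effects by shrinking the blocks as time passes.

PROPOSITION 4.3 (Persistence of the mass). *Let $K\ge1$, and let $\eta$ be sufficiently small depending on $K$. With high probability there are at least $n^\eta$ disjoint sets $I\subset[n-1]$ with $m(u_{\lfloor KL\rfloor}|_I)\ge n^{-1/4}$.*

PROOF. Put $C_1=C_0+3$ and $\varepsilon_k=2\eta(1+4C_1/L)^k$. Choose $\eta$ so small that

$$2\eta e^{4C_1K}\le\min\{1/16,1/(2C_1)\}.$$

The left side bounds $\varepsilon_k$ for all $k\le KL$. All error terms below are uniform in such $k$.

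For step $k$, write $\varepsilon=\varepsilon_k$ and $\beta=\lfloor n^{1-3\varepsilon}\rfloor/n$. Fix a maximal family of disjoint subsets of $[n-1]$ of size $\beta n$, which we call blocks. There are $(1+o(1))/\beta$ of them. A block $I$ is *good* if (4.3) holds and

$$n^{-\varepsilon}\le m(u_k^I)\le n^\varepsilon\quad\text{implies}\quad\Phi\big((Au_k^I)|_I\big)\ge(1-(C_0+1)\varepsilon)\,\beta\,\Phi(u_k^I).\tag{4.8}$$

Given the rows outside $I$, the vector $u^I_k$ is fixed and the coordinates $y_i$ of $(Au_k^I)|_I$ are independent. Suppose the premise of (4.8) holds, and consider

$$\sum_{i\in I}\psi(|y_i|^\alpha)\mathbf 1\{|y_i|^\alpha\le n^{-5\varepsilon}\}.$$

Its summands are at most $2n^{-5\varepsilon}$. By Lemma 4.2, its mean is at least $(1-C_0\varepsilon)\beta\Phi(u_k^I)\ge n^{-4\varepsilon}/8$. Chebyshev's inequality shows that (4.8) fails with probability $O(n^{-\eta})$.

By Lemma 4.1, Markov's inequality and a union bound over $k$, the following has high probability: $\mathcal E$ occurs, and at every step $k\le KL$ all but a fraction $n^{-\delta/2}$ of the blocks are good. On this event we show by induction that

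$$\Phi(u_k)\ge n^{-\varepsilon_k/2}.\tag{4.9}$$

This is clear for $k=0$. Assume it for $k$, and let $I$ be a good block. By (4.2) and (4.3),

$$\tfrac12n^{-\varepsilon/2}\le m(u_k)\le n^{\varepsilon/2}\qquad\text{and}\qquad m(u_k-u_k^I)\le n^{-2\varepsilon}.$$

So (4.7) gives $\Phi(u_k^I)=(1+o(1))\Phi(u_k)$, and the premise of (4.8) holds. The second bound in (4.3) is $o(\beta\Phi(u_k))$. Using (4.7) again, we obtain

$$\Phi(u_{k+1}|_I)\ge(1-(C_0+2)\varepsilon)\,\beta\,\Phi(u_k).\tag{4.10}$$

Summing over the good blocks,

$$\Phi(u_{k+1})\ge(1-C_1\varepsilon)\Phi(u_k)\ge e^{-2C_1\varepsilon}n^{-\varepsilon/2}=n^{-\varepsilon_{k+1}/2}.$$

This proves (4.9). At step $k=\lfloor KL\rfloor-1$ there are at least $n^\eta$ good blocks. By (4.10), each satisfies $m(u_{k+1}|_I)\ge n^{-4\varepsilon}\ge n^{-1/4}$. $\square$

4.4. *From the mass to the spectral radius.* We use the Littlewood–Offord inequality in the form proved by Kleitman [13]. If $N$ complex numbers of modulus greater than $t$ are given independent symmetric signs, then their sum lies in any given open disc of radius $t$ with probability at most $2^{-N}\binom N{\lfloor N/2\rfloor}=O(N^{-1/2})$.

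PROOF OF THEOREMS 1.1 AND 1.2. Only the lower bounds remain. Fix $K$, choose $\eta$ as in Proposition 4.3, and let $k=\lfloor KL\rfloor$. Let $A'$ be obtained from $A$ by resampling the last row, and let $f'$ denote the corresponding function in (4.1). The two matrices share $A_\varnothing$ and $u_k$, and

$$f_{k+1}-f'_{k+1}=\sum_j\zeta_j,\qquad\text{where }\zeta_j=(A_{nj}-A'_{nj})u_k(j).$$

Given $A_\varnothing$, the $\zeta_j$ are independent and symmetric. By (1.1) there is $c_0>0$ with

$$P\big(|\zeta_j|^\alpha>n^{-3/2}\,\big|\,A_\varnothing\big)\ge c_0\min\{1,n^{3/2}|u_k(j)|^\alpha/D\}.$$

On each set $I$ from Proposition 4.3 these probabilities sum to at least $c_0$. Hence the number of $j$ with $|\zeta_j|^\alpha>n^{-3/2}$ tends to infinity in probability. By the Littlewood–Offord inequality, with high probability,

$$|f_{k+1}-f'_{k+1}|\ge n^{-3/(2\alpha)}.$$

Taking logarithms in (4.1) and using Cauchy's estimate gives, on $\mathcal E$,

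$$\frac{\operatorname{tr}A^{k+1}-\operatorname{tr}A_\varnothing^{k+1}}{k+1}=f_{k+1}+O(\|f\|^2),$$

and similarly for $A'$. By (4.2), the error terms are $O(n^{-(2-2\eta)/\alpha})=o(n^{-3/(2\alpha)})$. Thus, with high probability,

$$2n\max\{\rho(A),\rho(A')\}^{k+1}\ge|\operatorname{tr}A^{k+1}-\operatorname{tr}(A')^{k+1}|\ge2n^{-2/\alpha}.$$

Since $k+1\ge KL$, the maximum is at least $r_K:=e^{-(1+2/\alpha)/K}$.

The matrices $A$ and $A'$ are conditionally independent and identically distributed given $A_\varnothing$. By Jensen's inequality,

$$P(\rho(A)<r_K)^2\le P(\rho(A)<r_K,\ \rho(A')<r_K)\to0.$$

So $\rho_n\ge r_K(\kappa nL)^{1/\alpha}$ with high probability, and $r_K\to1$ as $K\to\infty$. $\square$

## 5. The optimal cycle and almost sure asymptotics.

PROOF OF THEOREM 1.3. The variable $\Lambda_n^\alpha$ depends only on the standard weights $W_e=|\xi_e|^\alpha$. We may therefore assume that $\alpha=1/3$ and $\xi_e=W_e^3$. In the notation of Section 2.3, Proposition 2.2 gives $\sum_cw(c)^p\to0$ in probability, for some $p\in(1,2]$. With high probability no cycle has $w(c)\ge1$, that is, $\Lambda_n^\alpha<(1+\eta)nL$. This proves the upper bound.

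Now suppose that $\Lambda_n^\alpha\le(1-\varepsilon)nL$. Then $w(c)\le(1-\varepsilon)^{|c|}$ for every cycle. The matrix $B$ with entries $w_e^3/(1-\varepsilon)$ thus satisfies

$$\sum_cB(c)\le\sum_cw(c)^2\le\sum_cw(c)^p.$$

By (2.3), $|\det(1-zB)-1|\le\exp\{\sum_cB(c)\}-1$ on the unit disc. So, outside an event of vanishing probability, our supposition implies $\rho(B)<1$, which means

$$\rho_n^\alpha<(1-\varepsilon)^{1/3}(1+\eta)nL.$$

For small $\eta$ this has vanishing probability by Theorem 1.1. $\square$

PROOF OF THEOREM 1.4. Fix $\eta$ and $K\ge1$, and use the notation of Section 4 for each $n$. Let $G_n$ be the event that $q_\varnothing$ has no zeros in the closed unit disc and $\|f-f_1z\|\le1$. By Lemma 4.1, $P(G_n)\to1$. We have $f_1=A_{nn}$, and $u_k(n)=0$ for $k\ge1$. Hence $G_n$ is independent of $\{\xi_{jj}:j\ge n\}$.

Let $E_n=\{|A_{nn}|>2K\}$. On $E_n\cap G_n$, Rouché's theorem on the circle $|z|=1/K$ shows that $1-f$ has a zero inside this circle. By (4.1), $\rho_n>K(n\log n)^{1/\alpha}$.

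The events $E_n$ are independent, and their probabilities are of order $1/(n\log n)$. So infinitely many of them occur almost surely. Decomposing according to the last $n\in[N,N']$ for which $E_n$ occurs, we get

$$P\Big(\bigcup_{n=N}^{N'}(E_n\cap G_n)\Big)\ge P\Big(\bigcup_{n=N}^{N'}E_n\Big)\inf_{n\ge N}P(G_n).$$

Letting $N'\to\infty$ and then $N\to\infty$ shows that $E_n\cap G_n$ occurs infinitely often almost surely. As $K$ is arbitrary, the theorem follows. $\square$
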